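\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\am}{\mathfrak a}
\newcommand{\cc}{\mathfrak c}
\newcommand{\nl}{{\rm nl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\theenumi)}

\begin{document}

\title[Nonlinear waves on networks with multiple tunnel effect]{Nonlinear Klein-Gordon waves on networks with multiple tunnel effect: decay and modified scattering for almost all edge lengths}
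\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Klein-Gordon equation with a general quadratic nonlinearity on a finite network with semi-infinite branches. Speed, mass and nonlinearity may differ from edge to edge. We assume that the network has no loop, that the masses are not all equal, and that the smallest one occurs on a branch. For almost all lengths of the finite edges, we prove that small, smooth, compactly supported data give global solutions. These decay uniformly at the optimal rate $t^{-1/2}$, and on each branch they approach a free wave with an explicit logarithmic phase correction. Star-shaped networks are covered without exception. Arbitrarily many cycles are allowed, although they trap waves and make the resolvent lose derivatives.
\end{abstract}

\maketitle

\section{Introduction}

Ali Mehmeti, Haller-Dintelmann and R\'egnier \cite{AHR} diagonalized the Klein-Gordon operator on a star of half-axes carrying different speeds and masses. Among the intended uses of their formula they named the $L^\infty$-time decay in the presence of tunnel effect, more general networks, and global existence for nonlinear equations. The present paper treats these three questions together, for small data.

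The problem is the following. Let $\Gamma$ be a connected network with finitely many edges, of which $N_1,\dots,N_n$ are half-axes, called branches. On each edge $e$ consider
\begin{equation}\label{KG}
 [\partial_t^2-c_e\partial_x^2+a_e]u=f_e(u),\qquad f_e(u)=p_eu^2+q_eu^3+O(u^4),
\end{equation}
with Kirchhoff conditions at the vertices. Suppose that $\Gamma$ has no loop, that the $a_e>0$ are not all equal, and that the smallest of them occurs on a branch. Our main result, Theorem~\ref{main}, says that for almost all lengths of the finite edges, smooth compactly supported data of small size $\eps$ give global solutions with
\[ \|u(t)\|_{L^\infty(\Gamma)}\le C\eps(1+t)^{-1/2}. \]
Moreover, on $N_k$, with $y=x/(\sqrt{c_k}\,t)$,
\begin{equation}\label{asym}
 u=t^{-1/2}\Re\Bigl[\alpha_k(y)\,e^{-i\sqrt{1-y^2}\,(\sqrt{a_k}\,t-b_k|\alpha_k(y)|^2\log t)}\Bigr]+O(\eps t^{-\frac12-\frac1{40}}),
\end{equation}
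where $b_k=\frac38q_ka_k^{-1/2}+\frac5{12}p_k^2a_k^{-3/2}$. For the star of \cite{AHR} there is no exceptional set. In general neither loops nor all lengths can be admitted (Remark~\ref{sharp}).

The nonlinearity is of long range, so the estimate for a wave which leaves the vertices and is sent back by the nonlinearity may not lose any power of $t$. Two effects cause such losses. The first is the tunnel effect. A slow wave on a heavy branch arrives late and is passed to a lighter branch with a singular frequency profile, which costs $t^{1/4}$ in the usual weighted norm. The second is trapping. Cycles produce resonances close to the real axis, and then local decay costs derivatives.

Section~\ref{s2} fixes the framework. In Section~\ref{s3} we prove a limiting absorption principle with polynomial bounds for almost all lengths. Section~\ref{s4} studies a single branch, the rest of the network acting as a localized force. Both losses are removed in Section~\ref{s5}: the first by a norm of negative order at low frequencies, the second by showing that the nonlinearity reflects fast waves only with a gain of a power of $t$. The pieces are assembled in Section~\ref{s6}. No expansion in generalized eigenfunctions is needed.

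We close with earlier work. Linear $L^\infty$-decay with tunnel effect was studied for two branches in \cite{AM}, and on stars, for data in an energy band, in \cite{AHR2}. For the linear Schr\"odinger equation on networks see \cite{BI,AAN}. Resonances approaching the real axis are exhibited in \cite{CT}. For the cubic Schr\"odinger equation on a star with identical branches, modified scattering is studied in \cite{AIM}.

On the line with constant coefficients, \eqref{asym} is due to Delort \cite{De}; see also \cite{LS,HN}. The closest result to ours is that of Germain and Pusateri \cite{GP}, who add a Schwartz potential on the line. See also \cite{LLSS,CL} for threshold resonances and kinks. These works have one threshold and no trapping. We know of no published result of the type \eqref{asym} with several thresholds or on a network with cycles.

We use Shatah's normal form \cite{Sh,OTT}, the Lorentz boost as in \cite{Kl}, the phase correction of \cite{HN}, Kato smoothing (brought into modified scattering in \cite{CP}), and Enss' distinction between incoming and outgoing waves \cite{En}. Lemma~\ref{generic} adapts arguments of Friedlander \cite{Fr} and Berkolaiko and Liu \cite{BL}. Diophantine conditions on lengths are classical in the control of networks \cite{DZ}.

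\section{Data and functional analytic framework}\label{s2}

\paragraph{\bf Domain and functions} The connected graph $\Gamma$ has $E\ge0$ finite edges, identified with $(0,\ell_e)$, and $n\ge1$ branches $N_k$, identified with $(0,+\infty)$. Every edge, finite or not, carries $c_e,a_e>0$ and a real $f_e\in C^\infty(\R)$ as in \eqref{KG}. The branches are numbered so that $a_1\le\dots\le a_n$. Sobolev norms are taken edge by edge. We put $\rho=\jb x^{-6}$ on the branches and $\rho=1$ on the finite edges.

\paragraph{\bf Transmission conditions} At each vertex, $(T_0)$: $u$ is continuous, and $(T_1)$: $\sum_ec_eu_e'=0$, with outgoing derivatives.

\paragraph{\bf The operator} $A=(-c_e\partial_x^2+a_e)_e$ is self-adjoint on the $H^2$ functions satisfying $(T_0)$ and $(T_1)$. We assume throughout:
\begin{itemize}
\item[(G1)] $a_e\ge a_1$ for all edges, with strict inequality for at least one;
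\item[(G2)] every cycle contains at least two vertices of degree $\ge3$.
\end{itemize}
Condition (G2) is what we mean by the absence of loops.

\paragraph{\bf Solutions} Initial data are real, smooth, compactly supported and compatible: all time derivatives at $t=0$, computed from \eqref{KG}, satisfy $(T_0)$ and $(T_1)$. This is automatic for data vanishing near the vertices. By the standard energy method there is a unique smooth solution. It propagates at finite speed and exists as long as it stays bounded.

\paragraph{\bf Notation} For a pair $Y=(y,y')$ let
\[ \|Y\|_s=\|y\|_{H^s}+\|y'\|_{H^{s-1}},\qquad |Y|_s=\|y\|_{W^{s,\infty}}+\|y'\|_{W^{s-1,\infty}}. \]
We write $\partial^j$ for any derivative of order $j$ in $(t,x)$, and $I_T=[T,2T]$ for $T\ge1$. On $\R$, $D=-i\partial_x$, $P_{\le\kappa}$ is a smooth even Fourier cut-off equal to $1$ on $[-\kappa,\kappa]$ and supported in $[-2\kappa,2\kappa]$, and $P_{>\kappa}=1-P_{\le\kappa}$.

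\section{A limiting absorption principle for almost all lengths}\label{s3}

Call a bounded solution $u\ne0$ of $Au=\lambda u$, $(T_0)$, $(T_1)$, with $\lambda\in\R$, \emph{confined} if it vanishes on all branches with $a_k<\lambda$. Eigenfunctions and threshold resonances are of this kind.

\begin{lem}\label{generic}
For almost all $\ell\in(0,\infty)^E$ there is no confined solution.
\end{lem}

\begin{proof}
If $\lambda\le a_1$, then $\int c|u'|^2+(a-\lambda)|u|^2=0$, and $u=0$ by (G1).

Let $\lambda>a_1$ vary in a set $\mathcal J$ which is either one of the points $a_e$ or a component of their complement. Confined solutions form the kernel of a real matrix which is analytic in $(\lambda,\ell)$. The set where the kernel is nontrivial is a countable union of analytic manifolds. Suppose its projection to the $\ell$-space is not null. By Sard's theorem there is then an open set of lengths carrying an analytic family $\lambda(\ell)$, $u(\ell)$ of real confined solutions. After shrinking this set, the edges on which $u\not\equiv0$ do not depend on $\ell$.

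Let $\Gamma'$ be a component of their union, and restrict $u$ to it. Since $u=0$ on $N_1$, some vertex $v$ of $\Gamma'$ meets an edge outside $\Gamma'$, and $u$ vanishes at every such vertex. The edges of $\Gamma'$ at $v$ are therefore finite, with $u_e'(v)\ne0$. Discard any branch with $a_k=\lambda$; there $u$ is constant. Then $u$ is an eigenfunction of the Kirchhoff operator $A'$ on $\Gamma'$. Stretching an edge in the Rayleigh quotient gives Hadamard's formula
\begin{equation}\label{had}
 -\|u\|_{L^2}^2\,\partial_{\ell_e}\lambda=c_eu_e'^2+(\lambda-a_e)u_e^2 .
\end{equation}
The right side is positive for the edges at $v$. So $\lambda$ is not constant, $\mathcal J$ is an interval, and nothing was discarded.

Lengthen each edge of $\Gamma'$ at its end $v$ at the rate $1/u_e'(v)$. By \eqref{had} and $(T_1)$, $\dot\lambda=0$. Differentiating the vertex conditions and using $u_e''(v)=0$, we see that $\dot u$ is a second eigenfunction of $A'$. It satisfies $\dot u(v)=1$ and vanishes at any other vertex where $\Gamma'$ meets the rest of $\Gamma$.

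Shrink the open set so that the multiplicity of $\lambda(\ell)$ for $A'$ is constant. Then \eqref{had} holds on the whole eigenspace. Take $U=u_1+iu_2$, where $u_1,u_2$ is a real orthonormal basis of ${\rm span}(u,\dot u)$. Polarization gives $c_eU'^2+(\lambda-a_e)U^2=0$. Thus on each edge of $\Gamma'$, branches included, $U$ is a nonzero multiple of $e^{\pm i\xi_ex}$, where $\xi_e^2=(\lambda-a_e)/c_e$. In particular $U$ has no zero, so $v$ is the only vertex where $\Gamma'$ meets the rest of $\Gamma$.

At each vertex, $\sum c_eU_e'/U=0$. If $\Gamma'$ had edges with $\lambda<a_e$, the real part of this sum would be negative at a vertex maximizing $|U|$ among their endpoints. So all $\xi_e$ are real, and $\Gamma'$ contains no branch. Orient its edges by increasing phase. Each vertex then has an outgoing edge, so there is an oriented cycle $\gamma$, and $\sum_{e\in\gamma}\xi_e(\lambda(\ell))\ell_e\in2\pi\mathbb Z$.

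By Baire's theorem, one such identity holds on an open set. It forces $\partial_{\ell_e}\lambda=0$ for $e\notin\gamma$, whereas \eqref{had} is positive on all edges of $\Gamma'$. Hence $\Gamma'=\gamma$, contradicting (G2).
\end{proof}

\begin{prop}\label{lap}
There is an integer $d$ such that the following holds for almost all $\ell$, and always if $E=0$. For each compact $\cK\subset\Gamma$, the resolvent $R(\omega)=(A-\omega^2)^{-1}$, as a map from $L^2(\cK)$ to $\rho^{-1}H^1$, extends continuously to $\Im\omega\ge0$ with norm $O(\jb\omega^d)$. For real $\omega$,
\[ \|R'(\omega)\|\lesssim\jb\omega^d\Bigl(1+\sum_k|\omega^2-a_k|^{-1/2}\Bigr). \]
\end{prop}

\begin{proof}
On each edge take the particular solution given by variation of constants, vanishing for large $x$ on the branches. It is entire in $\omega$. Add combinations of $\cos\xi_ex$ and $\xi_e^{-1}\sin\xi_ex$ on the finite edges, and multiples of $e^{i\xi_kx}$ on the branches, where $\xi_k=\sqrt{(\omega^2-a_k)/c_k}$ is continued from $\Im\omega>0$ with $\Im\xi_k\ge0$. The vertex conditions become a square system $M(\omega)$, whose entries are entire except for the $\xi_k$.

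For real $\omega$, Green's formula shows that an element of its kernel carries no outgoing flux, so it is confined. By Lemma~\ref{generic}, $M(\omega)$ is invertible on $\R$ for almost all $\ell$.

For large $\omega>0$ use the basis $\cos\xi_ex,\sin\xi_ex$ and divide $(T_1)$ by $\omega$. The determinant becomes a continuous semialgebraic function $\Delta$ of $\theta=(e^{i\xi_e\ell_e})_e\in\mathbb T^E$ and $s=1/\omega\in[0,s_0]$. If $E=0$, it is, up to a constant, $\omega^{-1}\sum c_k\xi_k$, the Wronskian of \cite{AHR} divided by $\omega$, and it is bounded below.

Let $E\ge1$, and let $\mathcal W$ be the closure of $\{\Delta=0,\ s>0\}$. We claim $\dim\mathcal W\le E-1$. Otherwise its preimage under the local diffeomorphism $(\ell,\omega)\mapsto(\theta,s)$ contains an $E$-dimensional manifold. By Lemma~\ref{generic} this manifold has a null projection to the $\ell$-space, so it is everywhere tangent to $\partial_\omega$. Then one operator $A$ has an interval of eigenvalues, which is absurd.

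A compact semialgebraic set of dimension $\le E-1$ is covered by $O(r^{1-E})$ balls of radius $r$ \cite{YC}. Let $\ell$ lie in a fixed compact box and $\omega\in[j,j+1]$. The preimage of a ball of radius $2r$ projects into $O(j^E)$ sets of diameter $O(jr)$. So the $\ell$ for which $(\theta,s)$ comes $r$-close to $\mathcal W$ have measure $O(j^{2E}r)$. Take $r=j^{-2E-2}$ and apply the Borel-Cantelli lemma.

The \L ojasiewicz inequality \cite{BCR} gives $|\Delta|\gtrsim{\rm dist}(\cdot,\{\Delta=0\})^C$. We conclude that $|\Delta|\gtrsim\omega^{-C'}$ for large $\omega$ and almost all $\ell$, with $C'$ independent of $\ell$. Negative $\omega$ follow by conjugation.

Together with $\xi_k'=\omega/(c_k\xi_k)$, this gives both bounds on the real axis. The bound for $R$ persists for $\Im\omega\le c\jb\omega^{-C''}$ by perturbation. In the remaining region it follows from the spectral theorem.
\end{proof}

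From now on $\ell$ is as in Proposition~\ref{lap}.

\begin{cor}\label{local}
Let $(\partial_t^2+A)u=G$, where $u,G$ vanish for $t\le1$ and $G$ is supported in $\cK$. For $\frac12<s<1$,
\[ \|t^s\rho(u,u_x)\|_{L^2([1,T]\times\Gamma)}\lesssim\sum_{j\le d}\|t^s\partial_t^jG\|_{L^2([1,T]\times\Gamma)} . \]
\end{cor}

\begin{proof}
The map $(1+\partial_t)^dG\mapsto u$ is the Fourier multiplier $\tilde R=(1-i\omega)^{-d}R(\omega)$. It is causal, being bounded and holomorphic in the upper half-plane. So it suffices to show that $\tilde R$ acts on the vector-valued space $H^s(\R_\omega)$.

For $|h|\le1$ we have $\|\tilde R(\omega+h)-\tilde R(\omega)\|\lesssim|h|+r_h(\omega)$, with $\|r_h\|_{L^2}^2\lesssim h^2\log(2/|h|)$. Insert this in the norm $\int|h|^{-1-2s}\|g(\cdot+h)-g\|_{L^2}^2\,dh$ and use $H^s\subset L^\infty$.
\end{proof}

\section{The equation on a branch}\label{s4}

In this section and the next, $w$ is a smooth real solution of
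\[ w_{tt}-w_{xx}+w=f(w)+F,\qquad f(w)=pw^2+qw^3+O(w^4), \]
on $[1,T^*]\times\R$. It vanishes unless $t\ge2$ and $0\le x\le t+C_0$, and $F$ is supported in $x\in\cK=[0,C_0]$. Put $W=(w,w_t)$, $y=x/t$ and $b=\frac38q+\frac5{12}p^2$.

Let $w^\nl$ solve $(\partial_t^2-\partial_x^2+1)w^\nl=f(w)$ with zero data at $t=1$. The function $w^D(t,x)=w^\nl(t,x)-w^\nl(t,-x)$ solves the same equation on $x>0$, with a Dirichlet condition.

\begin{prop}\label{branch}
For every sufficiently small $\beta>0$ and every $d$, the following holds if $K$ is large. Suppose that $\delta$ is small and
\[ \|W(t)\|_{K+1}+\|F(t)\|_{H^K}\le\delta t^\beta,\qquad\|F\|_{L^2(I_T\times\R)}\le\delta T^{-1+\beta}. \]
Then, with constants independent of $T^*$:
\begin{enumerate}
\item $|W(t)|_{10}\lesssim\delta t^{-1/2}$;
\item $\|\rho(w^D,w^D_x)\|_{L^2(I_T\times\R)}+\|w^D\|_{L^2(I_T;H^d(\cK))}\lesssim\delta^2T^{-1+\beta}$;
\item if $T^*=\infty$, there is a continuous $\alpha$, vanishing outside $(0,1)$, with $|\alpha(y)|\lesssim\delta|y|^{3/8}$ and
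\[ w=t^{-1/2}\Re\bigl[\alpha(y)e^{-i\sqrt{1-y^2}\,(t-b|\alpha(y)|^2\log t)}\bigr]+O(\delta t^{-\frac12-\frac1{40}}). \]
If $\alpha=0$, then $\|W(t)\|_1\to0$.
\end{enumerate}
\end{prop}

The proof ends in Section~\ref{s5}. We fix a large absolute integer $k$, then $\beta$, then $K$. Unless stated otherwise $t\in I_T$, and $\Lambda=T^\beta$. The signs $\lesssim_*$ and $O_*$ allow a factor $T^{C\beta}$, with $C$ depending only on $k$. By interpolation,
\begin{equation}\label{Fint}
 \|F\|_{L^2(I_T;H^{d+10})}\lesssim\delta T^{-1+2\beta}.
\end{equation}
For a pair $Y=(u,u')$ put $JY=(u',u_{xx}-u)$ and $Y^c=u+i\jb D^{-1}u'$, so that $(JY)^c=-i\jb DY^c$.

\subsection*{The normal form}
Let $\mathsf k(s_1,s_2)$ be the kernel with Fourier transform $(3+4(\xi_1^2+\xi_1\xi_2+\xi_2^2))^{-1}$. It is a Bessel potential, so $\mathsf k$ and $\nabla\mathsf k$ are integrable against every polynomial. Write $\mathsf k[g,h](x)=\iint\mathsf k\,g(x-s_1)h(x-s_2)\,ds_1ds_2$. For pairs $W=(w,w')$ and $Y=(u,u')$ define
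\begin{gather*}
 B(W,Y)=\mathsf k[w,u]+2\mathsf k[w_x,u_x]+2\mathsf k[w',u'],\\
 \cB(W,Y)=(B,B'),\qquad B'=B(JW,Y)+B(W,JY).
\end{gather*}
On plane waves $e^{i(\xi_jx-\omega_jt)}$ with $\omega_j^2=\jb{\xi_j}^2$, the symbol of $B$ is $(\jb{\xi_1+\xi_2}^2-(\omega_1+\omega_2)^2)^{-1}$. Hence
\begin{equation}\label{nf}
 \cB(JW,Y)+\cB(W,JY)=J\cB(W,Y)+(0,wu).
\end{equation}

One derivative can be moved onto $\mathsf k$. So $B$, $B_x$ and $B'$ are sums of terms $\tilde{\mathsf k}[g,h]$, where $g\in\{w,w_x,w'\}$, $h\in\{u,u_x,u'\}$, and $\tilde{\mathsf k}$ has finite moments of all orders. The usual product estimates give, for integers $s\ge1$,
\begin{equation}\label{tame}
\begin{gathered}
 \|\cB\|_0\lesssim|W|_2\|Y\|_0,\qquad\|\cB\|_1\lesssim|W|_1\|Y\|_1,\qquad|\cB|_s\lesssim|W|_s|Y|_s,\\
 \|\cB\|_s\lesssim|W|_1\|Y\|_s+\|W\|_s|Y|_1 .
\end{gathered}
\end{equation}
The moments make $\cB$ \emph{quasi-local}: if the other factor or the output is localized by a power of $\jb x$, the inverse power may be inserted in the sup norm of a factor.

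Put $V=W-p\cB(W,W)$. By \eqref{nf},
\begin{equation}\label{Veq}
 V_t=JV+(0,F)+\cG,\qquad\cG=(0,f(w)-pw^2)-2p\cB(W,(0,f(w)+F)).
\end{equation}

\subsection*{The boost}
Let $L=x\partial_t+t\partial_x$. On Cauchy data of free waves it acts by $\cL Y=xJY+tY_x+(0,u_x)$. Put $Z=(z,z')=\cL W+(0,xf(w))$ and $Q=f'(w)$. Then $z=Lw$ and
\begin{equation}\label{Zeq}
 Z_t=JZ+(0,Qz)+(xF,tF_x).
\end{equation}
The symbol of $B$ is Lorentz invariant, so $\cL\cB(W,W)+(0,xw^2)=2\cB(W,\cL W)$. Therefore
\begin{equation}\label{LV}
 \cL V=Z-2p\cB(W,Z)+2p\cB(W,(0,xf(w)))-(0,x(f(w)-pw^2)).
\end{equation}
We measure $Z$ in the norm
\[ \|Z\|_{X_T}=\|\mu_T(D)Z\|_0,\qquad\mu_T(\xi)=1+|\xi|^{-1/2}\min(1,T|\xi|)^{\beta/2}. \]
Note that $\mu_S\le\mu_T\le(T/S)^{\beta/2}\mu_S$ for $S\le T$. Let $\eta=M\delta$, with $M$ large and $\delta$ small in terms of $M$. We make the bootstrap assumption
\begin{equation}\label{boot}
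 \|Z(t)\|_{X_t}\le\eta t^\beta,\qquad|W(t)|_{10}\le\delta^{3/4}t^{-1/2}.
\end{equation}
Implicit constants will not depend on $M$.

\subsection*{The profile}
For $|y|<1$ put $\xi_y=y/\sqrt{1-y^2}$ and $\tau=\sqrt{t^2-x^2}$, so that $\tau_t=\jb{\xi_y}$ and $\tau_x=-\xi_y$. Let $\vartheta(y)$ be a smooth cut-off, equal to $1$ for $|\xi_y|\le3\Lambda$ and supported in $|\xi_y|\le6\Lambda$. Write $\psi_h=(2\pi)^{-1/2}\int e^{i(x\xi-t\jb\xi)}h(\xi)\,d\xi$.

\begin{lem}\label{sp}
Let $h$ be supported in $[-2\Lambda,2\Lambda]$, with $\|h\|_{H^1}\le1$, and let $t\approx T$.
\begin{enumerate}
\item $\|\psi_{mh}-\vartheta m(\xi_y)\psi_h\|_{H^3}\lesssim_*T^{-1}\|m\|_{C^6([-6\Lambda,6\Lambda])}$.
\item $\psi_h=t^{-1/2}e^{-i\tau-i\pi/4}\jb{\xi_y}^{3/2}h(\xi_y)+r$, with $\|r\|_{L^\infty}\lesssim_*T^{-3/4}$ and $\|r\|_{L^2}\lesssim_*T^{-1/4}$. The main term is $0$ for $|y|\ge1$.
\end{enumerate}
\end{lem}

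\begin{proof}
i) Write $m(\xi)-\vartheta(y)m(\xi_y)=(y-\xi/\jb\xi)\,\tilde m(\xi,y)$ and integrate by parts in $\xi$. This gives $it^{-1}\psi_{\partial_\xi(\tilde mh)}$, where $\tilde m$ and its derivatives are $O_*(\jb y^{-1})$ times the norm of $m$. Bound the dependence on the parameter $y$ by Sobolev's inequality and use Plancherel's theorem. For the derivatives apply this to $\xi^jh$.

ii) If $\vartheta(y)\ne0$, subtract from $h$ a smooth cut-off times $h(\xi_y)$, to which the stationary phase formula applies. The rest is $O_*(|\xi-\xi_y|^{1/2})$. Estimate it directly for $|\xi-\xi_y|\le t^{-1/2}$, and integrate by parts elsewhere. If $\vartheta(y)=0$ there is no stationary point. The $L^2$ bound follows from the pointwise one for $|x|\le t$, and from i) with $m=1$ for $|x|>t$.
\end{proof}

Write $V^c=\psi_g$ with $g=g(t,\xi)$. Let $\psi^\flat=P_{\le\Lambda}V^c=\psi_{g^\flat}$, and define
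\[ \am=\vartheta(y)e^{i\tau}\psi^\flat,\qquad\Theta=b\jb\xi^2\int_1^t|g|^2\,\frac{ds}s,\qquad g_*=e^{-i\Theta}g,\qquad\kappa_0=T^{-3/10}. \]

\begin{lem}\label{profile}
Under \eqref{boot} we have $|W|_{10}\lesssim\eta t^{-1/2}$, $\|W\|_{10}\lesssim\eta$, and
\begin{gather}
 \|\jb\xi^kg_*(t)\|_{H^{7/8}}\lesssim\eta,\qquad\|\jb\xi^k(g_*(t)-g_*(T))\|_{H^{7/8}}\lesssim_*\eta T^{-1/32},\label{conv}\\
 t^{1/2}|\am|\lesssim\eta\jb{\xi_y}^{2-k}(y_++\kappa_0)^{3/8},\label{hold}\\
 \|\am_x\|_{H^2}\lesssim_*\eta T^{-1},\qquad\|\am_t\|_{L^2(I_T;H^1)}\lesssim_*\eta T^{-1/2},\label{slow}\\
 |\partial_x^jW|\lesssim\eta t^{-1/2}y_+^{3/8}+O_*(\eta T^{-3/4})\qquad(j\le3).\label{near}
\end{gather}
\end{lem}

\begin{proof}
Since $|x|\lesssim t$ on the support of $w$, \eqref{LV} and \eqref{tame} give $\|\cL V\|_0\lesssim\eta t^\beta$. This norm is equivalent to $\|\partial_\xi(\jb\xi g)\|_{L^2}$. Hence
\[ \|g\|_{H^1}+\|\jb\xi^Kg\|_{L^2}+\|\jb\xi^{10k}g\|_{L^\infty}\lesssim\eta t^\beta,\qquad\|g_*\|_{H^1}\lesssim_*\eta, \]
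and $\|V^c-\psi^\flat\|_{H^{10k}}\lesssim\eta T^{-2}$.

\emph{The equation for $g$.} In \eqref{Veq}, the terms containing $F$ and the terms of degree at least four are $O_*(\eta T^{-1/2})$ in $L^1(I_T;L^2)$. In the cubic terms we may replace $W$ by the pair with complex form $\psi^\flat$, at the same cost. These terms are averages of products of translates of $m(D)\psi^\flat$ and their conjugates.

Apply Lemma~\ref{sp}~ii) to each factor. Up to $O_*(\eta T^{-5/4})$ in $L^2$, the result is the value of the cubic terms on a plane wave with frequency $\xi_y$ and the local amplitude. It has the form $t^{-3/2}\sum_{j=\pm1,\pm3}e^{-ij\tau}h_j(\xi_y)$. Since $j\tau(t,x)=\tau(jt,jx)$ for $j>0$, Lemma~\ref{sp}~ii), read backwards, gives the Fourier transform of each term. Thus
\begin{equation}\label{ode}
 \partial_tg=\frac{ib}t\jb\xi^2|g|^2g+\frac1t\sum_{j=-1,\pm3}e^{it(\jb\xi-j\jb{\xi/j})}\Pi_j(t,\xi)+r,
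\end{equation}
with $\|r\|_{L^1(I_T;L^2)}\lesssim_*\eta T^{-1/4}$. Each $\Pi_j$ is a cubic monomial in $g^\flat(t,\xi/j)$ and its conjugate, with a coefficient of polynomial growth.

The constant $b$ arises as follows. If $Y$ is a plane wave with frequencies $(\omega_1,\xi_1)$, then $\cB(Y,(0,e^{i\xi_2x}))^c$ has the symbol $i\jb\xi^{-1}((\jb\xi-\omega_1)^2-\jb{\xi_2}^2)^{-1}$, where $\xi=\xi_1+\xi_2$. The harmonic $j=1$ comes from $(\omega_1,\xi_2)=(\jb\xi,0)$ with weight $\frac14$, and from $(-\jb\xi,2\xi)$ with weight $\frac18$. Adding the term $qw^3$ gives $\frac38q-2p^2(-\frac14+\frac1{24})=b$.

Passing to $g_*$ removes the first term of \eqref{ode}. The phases in the sum are $\gtrsim\jb\xi^{-1}$ in modulus, and $\|\partial_tg\|_{L^1(I_T;L^2)}\lesssim_*\eta$. Integration by parts in $t$ therefore gives $\|\jb\xi^{8k}(g_*(t)-g_*(T))\|_{L^2}\lesssim_*\eta T^{-1/4}$. Interpolation with the $H^1$ bound gives the second part of \eqref{conv}, and summation over dyadic $T$ gives the first.

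\emph{Consequences.} By \eqref{conv}, $\jb\xi^k|g|$ is bounded in $L^2\cap C^{3/8}$ by $C\eta$. With Lemma~\ref{sp}~ii) and \eqref{tame}, this yields the two bounds on $W$.

For $x\le0$ we have $W=0$, hence $|V|\lesssim\eta T^{-1}$. By Lemma~\ref{sp}~i),
\[ V=\bigl(\Re(\am e^{-i\tau}),\jb{\xi_y}\Im(\am e^{-i\tau})\bigr)+O_*(\eta T^{-1}). \]
So $\am=O_*(\eta T^{-1})$ for $x\le0$, and Lemma~\ref{sp}~ii) gives $|g(t,\xi)|\lesssim_*\eta T^{-1/4}$ for $\xi\le0$. H\"older continuity now gives \eqref{hold} and \eqref{near}.

Finally, apart from derivatives of $\vartheta$,
\[ \am_x=i\vartheta e^{i\tau}(D-\xi_y)\psi^\flat,\qquad\am_t=-i\vartheta e^{i\tau}(\jb D-\jb{\xi_y})\psi^\flat+\vartheta e^{i\tau}P_{\le\Lambda}((0,F)+\cG)^c . \]
So \eqref{slow} follows from Lemma~\ref{sp}~i).
\end{proof}

\section{The waves returning to the vertex}\label{s5}

We estimate $Z$ by duality. For $\Phi=(\phi,\phi')$ let
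\[ \Omega(Z,\Phi)=\int(z'\phi-z\phi')\,dx,\qquad\|\Phi\|_{X_T^*}=\|\mu_T(D)^{-1}\Phi\|_1 . \]
If $\Phi_t=J\Phi+R$, then \eqref{Zeq} gives
\begin{equation}\label{dual}
 \frac d{dt}\Omega(Z,\Phi)=\int(Qz\phi+tF_x\phi-xF\phi')\,dx+\Omega(Z,R).
\end{equation}
Let $I\subset I_T$ be an interval. Our task is to bound $\cI(\Phi)=\int_I\int Qz\phi\,dx\,dt$. Write $\|R\|=(\int_I\|R\|_1^2\,dt)^{1/2}$. We consider two cases:
\begin{itemize}
\item[(H)] $\sup_I\|\Phi\|_1+\|R\|\le1$;
\item[(L)] $\sup_I\|\Phi\|_{X_T^*}+\|R\|\le1$, and $\Phi$ has Fourier support in $[-2,2]$.
\end{itemize}
Put $\varphi=\Phi^c$. In case (L), for $T^{-1}\le\kappa\le1$,
\begin{equation}\label{low}
\begin{gathered}
 \|P_{\le1/T}\varphi\|_{L^\infty}\lesssim1,\qquad\|\varphi\|_{L^\infty}\lesssim_*1,\\
 \|P_{>\kappa}\varphi\|_{L^2}\lesssim\kappa^{-1/2},\qquad\|\partial_xP_{\le\kappa}\varphi\|_{L^2}\lesssim\kappa^{1/2}.
\end{gathered}
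\end{equation}
In particular, for every function $r$,
\begin{equation}\label{prod}
 \|r\varphi\|_{L^2}\lesssim\|r\|_{L^2}+T^{1/2}\|r\|_{L^\infty}.
\end{equation}
The same holds for translates, derivatives and frequency cut-offs of $\varphi$.

\begin{lem}\label{reduce}
Let $(B,B')=\cB(W,\Phi)$ and
\[ \cC\Phi=2p\cB((0,f(w)),\Phi)-\bigl(0,(Q-2pw)\phi+2pQB\bigr). \]
In both cases $\cI(\Phi)=\int_I\Omega(Z,\cC\Phi)\,dt+\mathcal E$, with $|\mathcal E|\lesssim\eta^2T^\beta$. In case {\rm(H)} we have $|\cI(\Phi)|\lesssim\eta^2T^\beta$. If in case {\rm(H)} also $\|\jb xR\|\lesssim1$, then $|\mathcal E|\lesssim_*\eta^2T^{-1/4}$.
\end{lem}

\begin{proof}
Apply \eqref{dual} to $\cB(W,\Phi)$ and use \eqref{nf}. This gives the formula, with
\begin{multline*}
 \mathcal E=2p\Bigl\{-\bigl[\Omega(Z,\cB(W,\Phi))\bigr]_{\partial I}-\int_I\!\!\int(tFB_x+xFB')\\
 +\int_I\Omega\bigl(Z,\cB((0,F),\Phi)+\cB(W,R)\bigr)\Bigr\}.
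\end{multline*}
The norm $\|\cB(W,\Phi)\|_1$ is $O(\eta T^{-1/2})$ in case (H), and $O(\eta)$ in case (L) by \eqref{prod}. This bounds the first term.

By \eqref{near} and quasi-locality, $\|(B_x,B')\|_{L^2(\cK)}\lesssim_*\eta T^{-3/4}$. With \eqref{Fint}, all terms containing $F$ are $O_*(\eta^2T^{-1/4})$.

Next, $\|\cB(W,R)\|_1\lesssim\eta T^{-1/2}\|R\|_1$, and also $\lesssim_*\eta T^{-3/4}\|\jb xR\|_1$ by \eqref{near}. Finally, $\|\cC\Phi\|_1\lesssim\eta^2T^{-1}$ in case (H).
\end{proof}

Put $\am^{(2)}=\am^2$, $\am^{(0)}=|\am|^2$ and $\am^{(-2)}=\bar\am^2$.

\begin{lem}\label{freeze}
Let $\Phi$ have Fourier support in $|\xi|\le2T^{2\beta}$. Then
\[ \cC\Phi=\Re\sum_{j=0,\pm2}\am^{(j)}e^{-ij\tau}\cc_j(\xi_y,D)\varphi+r, \]
where $\|r\|_1$ is $O_*(\eta^2T^{-3/2})$ in case {\rm(H)} and $O(\eta^2T^{-1})$ in case {\rm(L)}. The symbols $\cc_j(\xi,\xi')\in\mathbb C^2$ are smooth and independent of $w$. Their two components, and the derivatives of these, are $O(\jb\xi^C)$ and $O(\jb\xi^C\jb{\xi'})$ respectively, with $C$ absolute.
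\end{lem}

\begin{proof}
Keep the part of $\cC$ which is quadratic in $W$, and replace $W$ by $V$. The errors are averages of terms in which a translate of $\Phi$ or of a derivative is multiplied by a coefficient. This coefficient is $O(\eta^3T^{-1})$ in $H^2$ and $O(\eta^3T^{-3/2})$ in $W^{2,\infty}$.

Then replace $V^c$ by $\psi^\flat$, and each factor $m(D)\psi^\flat$, translations included, by $m(\xi_y)\am e^{-i\tau}$. By Lemma~\ref{sp}~i), the new coefficient errors are $O_*(\eta^2T^{-3/2})$ in $H^2$. Conclude with \eqref{low} and \eqref{prod}. The $\cc_j$ are obtained by evaluating $\cC$ on plane waves, and their bounds follow from the structure of $\cB$.
\end{proof}

As $k$ is large, \eqref{hold} absorbs the powers $\jb{\xi_y}^C$. Operators $\cc(\xi_y,D)$ are bounded on $L^2$ through Sobolev's inequality in the parameter.

A plane wave with frequencies $(\jb{\xi'},\xi')$, multiplied by $e^{-ij\tau}$, is acted on by $\partial_t-J$ to leading order through the matrix
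\[ \mathsf M_j(\xi_y,\xi')=\begin{pmatrix}-i\omega&-1\\ \jb{j\xi_y+\xi'}^2&-i\omega\end{pmatrix},\qquad\omega=j\jb{\xi_y}+\jb{\xi'}. \]
For $j=\pm2$,
\begin{equation}\label{det}
 \det\mathsf M_j=-4-2j\bigl(\jb{\xi_y}\jb{\xi'}-\xi_y\xi'\bigr).
\end{equation}

\subsection*{Slow waves}

\begin{prop}\label{slowwaves}
In case {\rm(L)}, $|\cI(\Phi)|\lesssim\eta^2T^\beta$.
\end{prop}

\begin{proof}
We may assume $T$ large. In Lemma~\ref{freeze} we replace $\cc_j(\xi_y,D)$ by $\cc_j=\cc_j(\xi_y,0)$. The error is $O(\eta^2T^{-1})$, since $\|\varphi_x\|_{L^2}\lesssim1$. Any term which is $O(\eta^2T^{-1})$ in $X_T^*$ contributes $O(\eta^3T^\beta)$.

\emph{The term $j=0$.} As a function of $y$, $h=t|\am|^2\cc_0$ is $O(\eta^2)$ in $H^{3/4}$. Indeed, $\jb{\xi_y}^3|g^\flat(\xi_y)|^2\cc_0$ has this property by \eqref{conv}. The difference of the two is $O_*(\eta^2T^{-1/4})$ in $L^2$ by Lemma~\ref{sp}~ii), and $O_*(\eta^2)$ in $H^1$ by \eqref{slow}.

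Let $\nu(\xi)=|\xi|^{1/2}+T^{-\beta/2}|\xi|^{(1-\beta)/2}$. Then $\mu_T^{-1}\jb\xi\lesssim\nu+|\xi|$ and $\|\nu(D)\varphi\|_{L^2}\lesssim1$. After the change of variable $x=ty$, the norm $\|\nu(D)\cdot\|_{L^2}$ becomes that of $\dot H^{1/2}\cap\dot H^{(1-\beta)/2}$. This space lies in $H^{1/2}+W^{1,\infty}$, which multiplication by $h\in H^{3/4}$ maps into $H^{1/2}$. Hence $\|\nu(D)(h\varphi)\|_{L^2}\lesssim\eta^2$. Also $\|\partial_x(h\varphi)\|_{L^2}\lesssim\eta^2$, by \eqref{slow}. So this term is $O(\eta^2T^{-1})$ in $X_T^*$.

\emph{The terms $j=\pm2$.} Take a smooth partition of unity $\vartheta_\kappa(y)$ on $[-1,1]$, indexed by dyadic $\kappa\in[\kappa_0,1]$. Here $|y|\approx\kappa$ on the support, except that $|y|\lesssim\kappa_0$ for the first index. By \eqref{hold},
\[ |\vartheta_\kappa\am^{(j)}\cc_j|\lesssim\eta^2T^{-1}\kappa^{3/4}. \]
In the piece with index $\kappa$, the part $P_{>\kappa}\varphi$ contributes $O(\eta^2T^{-1}\kappa^{1/4})$ in $\|\cdot\|_1$, which is summable. It remains to treat
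\[ S_{j,\kappa}=\vartheta_\kappa\am^{(j)}e^{-ij\tau}\cc_j\varphi_\kappa,\qquad\varphi_\kappa=P_{\le\kappa}\varphi . \]

For the first index, \eqref{low} and \eqref{slow} give
\[ \|S_{j,\kappa_0}\|_{L^2}+\kappa_0^{-1}\|\partial_xS_{j,\kappa_0}\|_{L^2}\lesssim_*\eta^2T^{-1/2}\kappa_0^{5/4}. \]
Since $\mu_T^{-1}\jb\xi\lesssim\kappa_0^{1/2}+\kappa_0^{-1/2}|\xi|$, this piece is $O_*(\eta^2T^{-41/40})$ in $X_T^*$.

For the other indices let $S=\sum S_{j,\kappa}$ and $\Psi=\sum\mathsf M_j(\xi_y,0)^{-1}S_{j,\kappa}$. By \eqref{det}, the $l$-th derivative in $y$ of $\mathsf M_j^{-1}$ is $O(\kappa^{-2-l}\jb{\xi_y}^C)$. By \eqref{prod}, $\|S_{j,\kappa}\|_1\lesssim\eta^2T^{-1/2}\kappa^{3/4}$. Hence
\[ \|S\|\lesssim\eta^2,\qquad\|\Psi\|_1\lesssim\eta^2T^{-1/8}. \]

Write a summand of $\Psi$ as $e^{-i(j\tau+t)}\mathsf u$, where $\mathsf u=(\mathsf u_1,\mathsf u_2)$ contains the factor $\sigma=e^{it}\varphi_\kappa$. Then $\Psi_t=J\Psi+S+\mathsf E$, where $\mathsf E$ is the sum of the terms
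\[ e^{-i(j\tau+t)}\bigl[\mathsf u_t-\bigl(0,\ 2ij\xi_y\partial_x\mathsf u_1-ij\tau_{xx}\mathsf u_1+\partial_x^2\mathsf u_1\bigr)\bigr]. \]
Each first derivative in $x$ comes with a factor $\xi_y$, and $\partial_ty=-y/t$. Both factors are of size $\kappa$, up to powers of $\jb{\xi_y}$. Moreover $\kappa^2T\ge1$ and $\sigma_t=e^{it}P_{\le\kappa}(i(1-\jb D)\varphi+R^c)$. In the norm $\|\cdot\|_1$, the contributions of index $\kappa$ are therefore bounded as follows:
\begin{itemize}
\item derivatives of $\sigma$, without $R$: $C\eta^2T^{-1}\kappa^{-2+\frac34+\frac32}=C\eta^2T^{-1}\kappa^{1/4}$;
\item the term with $R$: $C\eta^2T^{-1}\kappa^{-5/4}\|R\|_1$;
\item derivatives of functions of $y$, and $\tau_{xx}$: $C\eta^2T^{-3/2}\kappa^{-5/4}$;
\item derivatives of $\am$: $O_*\bigl(\eta T^{-1/2}\kappa^{-13/8}(\|\am_x\|_{H^2}+\|\am_t\|_{H^1})\bigr)$.
\end{itemize}
Use $\kappa\ge T^{-3/10}$ and \eqref{slow}. The integrals over $I$ of the last three bounds are $O_*(\eta^2T^{-1/80})$. Thus $\int_I\|\mathsf E\|_1\,dt+\|\mathsf E\|\lesssim\eta^2$.

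Now apply \eqref{dual} to $\Re\Psi$, which vanishes on $\cK$:
\[ \int_I\Omega(Z,\Re S)\,dt=\bigl[\Omega(Z,\Re\Psi)\bigr]_{\partial I}-\cI(\Re\Psi)-\int_I\Omega(Z,\Re\mathsf E)\,dt . \]
Up to a constant, $\eta^{-2}\Re\Psi$ is in case (H). So Lemma~\ref{reduce} bounds the right side by $C\eta^3T^\beta$.
\end{proof}

\subsection*{Fast waves}
Write $P_{>1}=m(D)+m(-D)$, with $m$ supported in $\xi\le-1$. The multiplier $m(D)$ selects the waves moving towards the vertex. Put $\zeta=Z^c$.

\begin{prop}\label{fastwaves}
Assume {\rm(H)} and $\|\jb xR\|\lesssim1$, and let $\Phi$ have Fourier support in $|\xi|\le2T^{2\beta}$.
\begin{enumerate}
\item If $\varphi=m(D)\varphi_0$, where $\varphi_0$ has the same support property and $\|\varphi_0\|_{H^1}\lesssim1$, then
\[ |\cI(\Phi)|\lesssim\eta^2\bigl(1+\sup_I\|m(D)\zeta\|_{L^2(x\ge\sqrt T)}\bigr). \]
\item If $\|(\phi,\phi_x,\phi')\|_{L^2(x\ge\sqrt T/2)}\lesssim T^{-1/4}$, then $|\cI(\Phi)|\lesssim\eta^2$.
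\end{enumerate}
\end{prop}

\begin{proof}
We may assume $T$ large. By Lemma~\ref{reduce}, only $\int_I\Omega(Z,\cC\Phi)\,dt$ matters. In ii), quasi-locality, \eqref{near} for $x\lesssim\sqrt T$ and the hypothesis give $\|\cC\Phi\|_1\lesssim_*\eta^2T^{-5/4}$, which suffices.

In i), use Lemma~\ref{freeze} and insert a cut-off $h(x/\sqrt T)$, where $h=0$ on $(-\infty,1]$ and $h=1$ on $[2,\infty)$. By \eqref{hold} this costs $O_*(\eta^2T^{-49/40})$. Now $\xi_y\ge0$ and $\xi'\le-1$, so $|\det\mathsf M_{\pm2}|\gtrsim1$ by \eqref{det}.

For $j=0$ write $\cc_0=c_+e_++c_-e_-$, with $e_\pm=(1,\mp i\jb{\xi'})$. Then $\mathsf M_0e_-=-2i\jb{\xi'}e_-$. Define $\mathfrak n_{\pm2}=\mathsf M_{\pm2}^{-1}\cc_{\pm2}$, $\mathfrak n_0=\frac i2\jb{\xi'}^{-1}c_-e_-$, and
\[ \Psi=\sum_jh\,\am^{(j)}e^{-ij\tau}\mathfrak n_j(\xi_y,D)\varphi . \]
Then $\|\Psi\|_1\lesssim_*\eta^2T^{-1}$, and $\Psi_t-J\Psi$ reproduces all terms except the one with $c_+$. The error consists of terms with $R$, or with a derivative of $h$, of $\am$ or of a function of $y$. By \eqref{slow}, its norm $\|\cdot\|_1$ has integral $O_*(\eta^2T^{-1/2})$. So by \eqref{dual} all these terms contribute $O_*(\eta^3T^{-1/2})$.

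For the remaining term put $H=h|\am|^2c_+(\xi_y,D)\jb D\varphi_0$. It is supported in $x\ge\sqrt T$, and $\|H\|_{L^2}\lesssim\eta^2T^{-1}$ by \eqref{hold}. The first two $x$-derivatives of the coefficient $h|\am|^2c_+$ are $O_*(\eta^2T^{-3/2})$. We may therefore commute $m(D)$ and $\jb D^{-1}$ with it, at this cost. The term becomes $(\jb D^{-1}m(D)H,-im(D)H)$, and its pairing with $Z$ is $i\int\overline{m(D)\zeta}\,H\,dx$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{branch}]
For free waves, Plancherel's theorem in $t$ at fixed $x$ gives
\begin{equation}\label{kato}
 \|\jb x^{-1}\phi\|_{L^2(I_T\times\R)}\lesssim\|\Phi\|_{X_T},\qquad\|\jb x^{-1}\phi_x\|_{L^2(\R^2)}\lesssim\|\Phi\|_{X_T^*}.
\end{equation}
In the first bound, the frequencies $|\xi|\le1/T$ are treated by Bernstein's inequality.

\emph{Step 1: the bootstrap.} Test $Z(t)$ against a free wave with $\|\Phi\|_{X_t^*}=1$. For $S\le t$ we have $\|\Phi\|_{X_S^*}\le(t/S)^{\beta/2}$. On $I_S$ apply Lemma~\ref{reduce} to $P_{>1}\Phi$ and Proposition~\ref{slowwaves} to $P_{\le1}\Phi$. In \eqref{dual}, the term $\iint tF\phi_x$ is bounded by \eqref{kato}, and $\iint xF\phi'$ by \eqref{low}. Summing over dyadic $S$,
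\[ \|Z(t)\|_{X_t}\lesssim\sum_{S\le t}(t/S)^{\beta/2}(\delta+\eta^2)S^\beta\lesssim(\delta+\eta^2)t^\beta . \]
With Lemma~\ref{profile}, this improves \eqref{boot} when $M$ is large and $\delta$ is small. By continuity \eqref{boot} holds on $[1,T^*]$, and from now on $\eta\approx\delta$. This proves i).

If $T^*=\infty$, then $g_*$ has a limit $g_\infty$ by \eqref{conv}, and $\Theta-b\jb\xi^2|g_\infty|^2\log t$ converges uniformly. Both limits are reached at the rate $t^{-1/40}$, and $g_\infty=0$ for $\xi\le0$. Lemma~\ref{sp}~ii) now gives iii), with $|\alpha(y)|=\jb{\xi_y}^{3/2}|g_\infty(\xi_y)|$.

\emph{Step 2: local bound for $z^\nl=Lw^\nl$.} This function solves $(\partial_t^2-\partial_x^2+1)z^\nl=Qz$ with zero data. Let $G$ be supported in $t\in I_T$, with $\|\jb xG\|_{L^2}\le1$. Let $\Phi_t=J\Phi+(0,G)$ with $\Phi(2T)=0$. The dual of \eqref{kato} gives $\|\Phi(t)\|_{X_T^*}\lesssim1$, and $\iint z^\nl G=\iint Qz\phi$. The summation of Step 1 yields
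\begin{equation}\label{znl}
 \|\jb x^{-1}z^\nl\|_{L^2(I_T\times\R)}\lesssim\delta^2T^\beta .
\end{equation}

\emph{Step 3: the gain for fast waves.} Let $\zeta^\nl=(z^\nl,z^\nl_t)^c$. The crude bound $\|\zeta^\nl\|_{H^K}\lesssim\delta^2T^3$ makes the frequencies above $\Lambda$ negligible. For $x\ge1$ and $s\ge0$, non-stationary phase gives
\begin{equation}\label{enss}
 |e^{-is\jb D}m(D)h(x)|+|e^{is\jb D}m(-D)h(x)|\lesssim(x+s)^{-10}\sum_{l\le10}\|\partial_\xi^l\hat h\|_{L^1}.
\end{equation}
By \eqref{Zeq}, $\zeta-\zeta^\nl$ is generated by $(xF,tF_x)$. So \eqref{enss} implies
\[ \|m(D)(\zeta-\zeta^\nl)\|_{L^2(x\ge\sqrt T)}\lesssim\delta . \]

Let $\mathsf Y=\sup_tt^{-\beta/2}\|m(D)\zeta^\nl(t)\|_{L^2}$, the supremum being taken over a bounded time interval. Test $\zeta^\nl(t)$ against free waves with $\varphi=m(D)P_{\le\Lambda}\varphi_0$. The intervals $I_S$ with $S\le\sqrt T$ contribute $O(\delta^2T^{\beta/2})$, by Lemma~\ref{reduce}. Each of the others contributes $O(\delta^2(1+\mathsf YS^{\beta/2}))$, by Proposition~\ref{fastwaves}~i). Hence $\mathsf Y\lesssim\delta^2+\delta^2\mathsf Y$, and so $\mathsf Y\lesssim\delta^2$.

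Now repeat Step 2 with $P_{>1}P_{\le\Lambda}G$ in place of $G$, where $G$ is supported in $|x|\le C_0$. Split $\varphi$ into its parts with multipliers $m(D)$ and $m(-D)$. Treat $S\le\sqrt T$ as before. For $S>\sqrt T$, the first part is covered by Proposition~\ref{fastwaves}~i) and the bound on $\mathsf Y$. The second is covered by Proposition~\ref{fastwaves}~ii), thanks to \eqref{enss}. We obtain
\[ \|P_{>1}z^\nl\|_{L^2(I_T\times[-C_0,C_0])}\lesssim\delta^2T^{\beta/2}. \]
Interpolate this with the crude bound, taking $K\gg d/\beta$, and use \eqref{znl} for $P_{\le1}z^\nl$. This gives
\begin{equation}\label{znld}
 \|z^\nl\|_{L^2(I_T;H^d(-C_0,C_0))}\lesssim\delta^2T^\beta .
\end{equation}

\emph{Step 4: proof of \rm ii).} The pair $(w^\nl,w^\nl_t)-p\cB(W,W)$ solves $Y_t=JY+\cG$. By \eqref{tame} and \eqref{Fint}, $\int_{I_T}\|\cG\|_{d+5}\,dt\lesssim\delta^2T^\beta$. So \eqref{kato} and Minkowski's inequality give
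\[ \|\jb x^{-1}\partial_x^jw^\nl_t\|_{L^2(I_T\times\R)}\lesssim\delta^2T^\beta\qquad(1\le j\le d+1). \]
As $w^D_t$ is odd, also $\|\jb x^{-3}w^D_t\|_{L^2(I_T\times\R)}\lesssim\delta^2T^\beta$. Finally,
\[ t\,w^D_x(t,x)=z^\nl(t,x)+z^\nl(t,-x)-x\,w^D_t(t,x),\qquad w^D(t,0)=0 . \]
Thus \eqref{znl} and \eqref{znld} imply ii).
\end{proof}

\section{Global existence and modified scattering}\label{s6}

\begin{theo}\label{main}
Assume {\rm(G1)} and {\rm(G2)}, and let $\beta>0$ be small. There is an integer $K$ such that the following holds for almost all lengths $\ell$, and always if $E=0$.

For every compact $\cK_0\subset\Gamma$ there are $\eps_0,C>0$ with this property. Let $(u_0,u_1)$ be real, smooth, compatible data supported in $\cK_0$, with $\eps=\|(u_0,u_1)\|_{K+1}\le\eps_0$. Then the solution $u$ of \eqref{KG}, $(T_0)$, $(T_1)$ is global, and:
\begin{enumerate}
\item $\|(u,u_t,u_x)(t)\|_{L^\infty(\Gamma)}\le C\eps(1+t)^{-1/2}$ for $t\ge0$.
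\item $\|\rho u\|_{L^2(I_T\times\Gamma)}\le C\eps T^{-1+\beta}$ and $\|\rho u(t)\|_{L^\infty(\Gamma)}\le C\eps(1+t)^{-1+2\beta}$.
\item There are continuous functions $\alpha_k=O(\eps)$, vanishing outside $(0,1)$, such that \eqref{asym} holds uniformly on $N_k$ for $t\ge1$.
\item If $u\ne0$, then some $\alpha_k\ne0$. In particular, the rate in {\rm i)} is optimal for every nonzero solution.
\end{enumerate}
\end{theo}

\begin{proof}
Let $U=(u,u_t)$. For a solution on $[0,T^*]$, $T^*\ge4$, put
\[ \delta=\sup_t\jb t^{-\beta}\sum_{j\le K+1}\|\partial^ju(t)\|_{L^2}+\sup_{I_T\subset[1,T^*]}T^{1-\beta}\|\rho(u,u_x)\|_{L^2(I_T\times\Gamma)} . \]
For $T^*=4$ the local theory gives $\delta\lesssim\eps$. We show that $\delta\lesssim\eps+\delta^2$ whenever $\delta$ is small. By continuity, $u$ is then global and $\delta\lesssim\eps$.

\emph{Step 1: the branches.} For large $K$, interpolation and Sobolev's inequality in $(t,x)$ give
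\begin{equation}\label{loc}
 \|\rho\,\partial^ju\|_{L^2(I_T\times\Gamma)}+\|\rho\,\partial^ju\|_{L^\infty(I_T\times\Gamma)}\lesssim\delta T^{-1+2\beta}\qquad(j\le d+10).
\end{equation}
Let $\chi$ be smooth, with $\chi=0$ for $x\le x_0$ and $\chi=1$ for $x\ge x_0+1$. Choose $x_0\ge1$ so large that $w_k=\chi u|_{N_k}$ vanishes for $t\le\max(2,2/\sqrt{a_k})$. Extended by zero, $w_k$ solves \eqref{KG} on $\R$ with the additional force
\[ F_k=-c_k(2\chi'u_x+\chi''u)+\chi f_k(u)-f_k(\chi u). \]
In the variables $(\sqrt{a_k}\,t,\sqrt{a_k/c_k}\,x)$, Proposition~\ref{branch} applies, with $C\delta$ and $d+4$ in place of $\delta$ and $d$. Together with \eqref{loc} it gives $|U(t)|_1\lesssim\delta\jb t^{-1/2}$. Interpolation on unit squares then shows that
\begin{equation}\label{half}
 \|\partial^ju\|_{L^\infty}\lesssim\delta\qquad(j\le K/2+1).
\end{equation}

\emph{Step 2: local decay.} The function $\tilde u=u-\sum_k\chi w_k^D$ satisfies $(T_0)$, $(T_1)$ and
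\[ (\partial_t^2+A)\tilde u=G_0+\sum_kc_k\bigl(2\chi'\partial_xw_k^D+\chi''w_k^D\bigr),\qquad G_0=f(u)-\sum_k\chi f_k(w_k). \]
The right side has a fixed compact support. Its time derivatives of order $\le d$ are $O(\delta^2T^{-1+\beta})$ in $L^2(I_T\times\Gamma)$. For $G_0$ this follows from \eqref{loc}. For $w_k^D$ it follows from Proposition~\ref{branch}~ii): even time derivatives are given by the equation, and odd ones by interpolation in $t$.

Multiply $\tilde u$ by a cut-off vanishing for $t\le1$ and equal to $1$ for $t\ge2$. This adds a source of size $\eps$ with compact support. Corollary~\ref{local} with $s=1-\beta/2$, and Proposition~\ref{branch}~ii) again, give
\[ \|\rho(u,u_x)\|_{L^2(I_T\times\Gamma)}\lesssim(\eps+\delta^2)T^{-1+\beta}. \]

\emph{Step 3: high derivatives.} Here no smoothing estimate is available, because of trapping. Let $W_k=(w_k,\partial_tw_k)$. Let $\cB_k$ be $p_k/a_k$ times the form $\cB$, written in the original variables on $N_k$. Put $\check U=U-\sum_k\chi\cB_k(W_k,W_k)$, and let $\mathbb A(u,u')=(u',-Au)$. By \eqref{nf}, $\check U_t=\mathbb A\check U+(0,G_0)+G_1$, where on $N_k$
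\[ G_1=\chi\bigl[(0,f_k(w_k)-p_kw_k^2)-2\cB_k(W_k,(0,f_k(w_k)+F_k))\bigr]+[\mathbb A,\chi]\cB_k(W_k,W_k). \]
The force $F_k$ and the commutator are compactly supported. So \eqref{tame} and quasi-locality give
\[ \|G_1\|_{K+1}\lesssim\bigl(\delta^2\jb t^{-1}+\|\rho(u,u_x,u_t)\|_{L^\infty}\bigr)\|U\|_{K+1}. \]
By the $L^2$ part of \eqref{loc} and Sobolev's inequality, the second coefficient has integral $O(\delta T^{-1/2+2\beta})$ over $I_T$. Since $G_1$ vanishes near the vertices, it belongs to the domain of $\mathbb A^K$. Its Duhamel integral $U_1$ therefore satisfies $\|U_1(t)\|_{K+1}\lesssim\delta^2\jb t^\beta$.

The pair $\check U-U_1$ solves the linear problem with source $G_0$ and data $(u_0,u_1)$. Apply the energy estimate to its time derivatives of order $\le K$. On each box $\mathcal Q$, the product of a unit time interval and an edge of the compact set carrying $G_0$, Moser's inequality gives
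\[ \|G_0\|_{H^K(\mathcal Q)}\lesssim\|u\|_{L^\infty(\mathcal Q)}\|u\|_{H^K(\mathcal Q)} . \]
By \eqref{loc}, the first factors have sum $O(\delta)$. So these energies are $O(\eps+\delta^2\jb t^\beta)$.

The equation converts time derivatives into space derivatives and conversely, with errors $O(\delta^2\jb t^\beta)$ by \eqref{half}. Also $\|U-\check U\|_{K+1}\lesssim\delta^2$. Hence $\|\partial^ju(t)\|_{L^2}\lesssim(\eps+\delta^2)\jb t^\beta$ for $j\le K+1$, and the bootstrap closes.

\emph{Step 4: conclusion.} Assertions i) and ii) are now proved. For $x\ge x_0+1$, assertion iii) is Proposition~\ref{branch}~iii) in the original variables. For $x\le x_0+1$, both $u$ and the main term of \eqref{asym} are $O(\eps t^{-7/8})$.

If all $\alpha_k$ vanish, then $\|U(t)\|_1\to0$, by Proposition~\ref{branch}~iii) and \eqref{loc}. For small solutions the conserved energy is comparable to $\|U\|_1^2$. Hence $u=0$, which proves iv).
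\end{proof}

\begin{rem}\label{sharp}
Let the nonlinearity be odd. Suppose two edges have the same endpoints, length and coefficients. Take a small solution of the Dirichlet problem on one of them, its negative on the other, and zero elsewhere. This solves the problem on $\Gamma$ and does not decay. So an exceptional set of lengths is unavoidable. On an edge whose two ends coincide, the Dirichlet solutions which are odd about the midpoint do the same for every length. So (G2) cannot be dropped.

Condition (G1) serves only to exclude eigenvalues $\le a_1$ and a resonance at $a_1$. The proof of Theorem~\ref{main} applies to any network with $A\ge a_1$ for which the conclusion of Proposition~\ref{lap} holds. Networks with bound states, or with all masses equal, are not treated here.
\end{rem}

\begin{thebibliography}{99}
\bibitem{AM} F. Ali Mehmeti, \emph{Spectral theory and $L^\infty$-time decay estimates for Klein-Gordon equations on two half axes with transmission: the tunnel effect}, Math. Methods Appl. Sci. 17 (1994), 697--752.
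\bibitem{AAN} F. Ali Mehmeti, K. Ammari, S. Nicaise, \emph{Dispersive effects for the Schr\"odinger equation on finite metric graphs with infinite ends}, arXiv:2310.16628.
\bibitem{AHR} F. Ali Mehmeti, R. Haller-Dintelmann, V. R\'egnier, \emph{Multiple tunnel effect for dispersive waves on a star-shaped network: an explicit formula for the spectral representation}, arXiv:1012.3068.
\bibitem{AHR2} F. Ali Mehmeti, R. Haller-Dintelmann, V. R\'egnier, \emph{The influence of the tunnel effect on $L^\infty$-time decay}, arXiv:1104.2993.
\bibitem{AIM} K. Aoki, T. Inui, H. Miyazaki, H. Mizutani, K. Uriya, \emph{Asymptotic behavior for the long-range nonlinear Schr\"odinger equation on star graph with the Kirchhoff boundary condition}, arXiv:2006.13490.
\bibitem{BI} V. Banica, L. I. Ignat, \emph{Dispersion for the Schr\"odinger equation on networks}, J. Math. Phys. 52 (2011).
\bibitem{BL} G. Berkolaiko, W. Liu, \emph{Simplicity of eigenvalues and non-vanishing of eigenfunctions of a quantum graph}, J. Math. Anal. Appl. 445 (2017).
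\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{CL} G. Chen, J. L\"uhrmann, \emph{Asymptotic stability of the sine-Gordon kink}, arXiv:2411.07004.
\bibitem{CP} G. Chen, F. Pusateri, \emph{The 1d nonlinear Schr\"odinger equation with a weighted $L^1$ potential}, arXiv:1912.10949.
\bibitem{CT} Y. Colin de Verdi\`ere, F. Truc, \emph{Topological resonances on quantum graphs}, Ann. Henri Poincar\'e 19 (2018).
\bibitem{DZ} R. D\'ager, E. Zuazua, \emph{Wave Propagation, Observation and Control in 1-d Flexible Multi-structures}, Springer, 2006.
\bibitem{De} J.-M. Delort, \emph{Existence globale et comportement asymptotique pour l'\'equation de Klein-Gordon quasi lin\'eaire \`a donn\'ees petites en dimension 1}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), 1--61; erratum, 39 (2006).
\bibitem{En} V. Enss, \emph{Asymptotic completeness for quantum mechanical potential scattering I}, Comm. Math. Phys. 61 (1978).
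\bibitem{Fr} L. Friedlander, \emph{Genericity of simple eigenvalues for a metric graph}, Israel J. Math. 146 (2005).
\bibitem{GP} P. Germain, F. Pusateri, \emph{Quadratic Klein-Gordon equations with a potential in one dimension}, arXiv:2006.15688.
\bibitem{HN} N. Hayashi, P. I. Naumkin, \emph{Quadratic nonlinear Klein-Gordon equation in one dimension}, J. Math. Phys. 53 (2012).
\bibitem{Kl} S. Klainerman, \emph{Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{LLSS} H. Lindblad, J. L\"uhrmann, W. Schlag, A. Soffer, \emph{On modified scattering for 1D quadratic Klein-Gordon equations with non-generic potentials}, arXiv:2012.15191.
\bibitem{LS} H. Lindblad, A. Soffer, \emph{A remark on asymptotic completeness for the critical nonlinear Klein-Gordon equation}, Lett. Math. Phys. 73 (2005).
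\bibitem{OTT} T. Ozawa, K. Tsutaya, Y. Tsutsumi, \emph{Global existence and asymptotic behavior of solutions for the Klein-Gordon equations with quadratic nonlinearity in two space dimensions}, Math. Z. 222 (1996), 341--362.
\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein-Gordon equations}, Comm. Pure Appl. Math. 38 (1985), 685--696.
\bibitem{YC} Y. Yomdin, G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}

\end{document}
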